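\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{parskip}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\df}[1]{\textbf{\textit{#1}}}
\newcommand{\mc}{\mathcal}
\newcommand{\mb}{\mathbb}
\newcommand{\eps}{\varepsilon}
\newcommand{\tri}{\triangle}
\DeclareMathOperator{\mcp}{MacP}
\DeclareMathOperator{\omcp}{\widetilde{MacP}}
\DeclareMathOperator{\gr}{Gr}
\DeclareMathOperator{\ogr}{\widetilde{Gr}}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\prism}{prism}

\begin{document}

\begin{center}
{\Large Homotopy inequivalence of Grassmannians and MacPhersonians\\ in every rank above 3}
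\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We disprove the conjecture that MacPhersonians are homotopy equivalent to Grassmannians. It fails in rank 4 on 176 elements, and more generally whenever the rank and the corank are finite, both are at least 4, and one is at least 172. If both are at least 4, the total mod 2 Betti number of the MacPhersonian on $n$ elements is $2^{\Omega(n^2)}$.
\end{abstract}

\section{Introduction}

\subsection{Motivation and history}

The signs of the Pl\"ucker coordinates of a $k$-dimensional subspace of $\mb R^n$ define an oriented matroid. The MacPhersonian is the poset of all rank $k$ oriented matroids on $n$ elements, whether or not they arise in this way. It is the classifying object behind the formula of Gelfand and MacPherson for Pontrjagin classes \cite{GM}. The MacPhersonian conjecture, recorded by Mn\"ev and Ziegler \cite{MZ}, predicts that this poset has the homotopy type of the real Grassmannian.

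Babson proved the conjecture in rank 2 \cite{Babson} (see also \cite{Abawonse}), and Dobbins proved it in rank 3 \cite{Dobbins}. In arbitrary rank, Anderson studied the homotopy groups \cite{Anderson}, and Anderson and Davis showed that the mod 2 cohomology of the MacPhersonian surjects onto that of the Grassmannian \cite{AD1,AD2}. A published proof of the whole conjecture was withdrawn \cite{Biss}.

Several neighboring statements are known to be false. Mn\"ev and Richter-Gebert found oriented matroids with disconnected extension spaces \cite{MR}, and Liu showed that realizable ones exist \cite{Liu2}. Gu and Knauer recently found disconnected mutation graphs in every rank from 7 on \cite{GK}. These results either fix an ambient oriented matroid or restrict the allowed moves, and they leave the MacPhersonian conjecture open; see \cite{Liu2} and the recent account in \cite{Strausz}. Here we show that the conjecture is false, and that rank 3 is the last rank in which it holds for all $n$.

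\subsection{Main theorem}

Let $\gr_{k,n}$ and $\ogr_{k,n}$ be the real Grassmannian and the oriented real Grassmannian. Let $\omcp_{k,n}$ be the poset of rank $k$ chirotopes on $n$ elements in the weak order, and let $\mcp_{k,n}$ be its quotient by $\chi\mapsto-\chi$. We write $\|Q\|$ for the geometric realization of the order complex of a poset $Q$. The \df{total Betti number} of a space is
\[
\beta(X)=\sum_j\dim H_j(X;\mb F_2),
\]
and $\beta(Q)=\beta(\|Q\|)$. The Schubert cells give $\beta(\gr_{k,n})=\binom nk$ \cite{MS}. Throughout, $n$ is finite.

\begin{theorem}\label{thmMain}
If $\min(k,n-k)\ge4$ and $\max(k,n-k)\ge172$, then
\[
\beta(\mcp_{k,n})>\binom nk .
\]
Hence $\|\mcp_{k,n}\|$ is not homotopy equivalent to $\gr_{k,n}$. For the same $k$ and $n$, the space $\|\omcp_{k,n}\|$ is not homotopy equivalent to $\ogr_{k,n}$.
\end{theorem}

\begin{theorem}\label{thmGrowth}
If $n$ is sufficiently large and $4\le k\le n-4$, then $\beta(\mcp_{k,n})$ and $\beta(\omcp_{k,n})$ are both at least $2^{n^2/16000}$.
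\end{theorem}

The conjecture is elementary in rank at most 1, and duality gives $\mcp_{k,n}\cong\mcp_{n-k,n}$. So Theorem \ref{thmMain} and the results of Babson and Dobbins combine to give the following.

\begin{corollary}
For $n\ge343$, the space $\|\mcp_{k,n}\|$ is homotopy equivalent to $\gr_{k,n}$ if and only if $\min(k,n-k)\le3$.
\end{corollary}

Only finitely many pairs $(k,n)$ remain undecided, and we have not tried to minimize the number 172. Our argument needs finite dimensional spaces. It does not decide whether $\|\mcp_{k,\infty}\|$ is homotopy equivalent to $\gr_{k,\infty}$ for $k\ge4$.

\subsection{Outline}

Rather than study the whole MacPhersonian, we study the oriented matroids fixed by a group of reflections. By Smith theory, the total Betti number of this fixed set is a lower bound for that of the MacPhersonian. We build the group from a multigraph $G$ on $k$ vertices. One of the fixed oriented matroids has a spherical class below it, and the elements above it are lifts of $G$. Every additional component of the poset of nonzero lifts then gives a new homology class. It remains to find a multigraph on 4 vertices for which this poset has many components.

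Section \ref{secTools} collects tools. Section \ref{secCount} states the two main lemmas and deduces the theorems. The first lemma is proved in Section \ref{secMirrors} from four further lemmas, which are proved in Section \ref{secFrames}. The second is proved in Section \ref{secLocking}.

The closest earlier work is that of Liu \cite{Liu1,Liu2}. The lift $\sigma_0$ in Subsection \ref{subBoxes} is his perturbation of the affine arrangement of type $A_3$, with periodic signs in place of his random ones, and the idea that its triangles block one another is his. He obtains a disconnected extension space by perturbing the directions of the hyperplanes and passing to an unspecified subconfiguration. Our reduction needs the unperturbed directions, and the construction in Subsection \ref{subTubes} is what allows us to keep them. The matroids in Section \ref{secMirrors} are Zaslavsky's frame matroids \cite{Zaslavsky}. Lemma \ref{lemSubdivision} is an instance of the known relation between lifts, mixed subdivisions and root polytopes \cite{HRS,Postnikov}; we include a direct proof.

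\subsection{Chirotopes}

We regard a ground set of size $n$ as $n$ pairs $\{x,-x\}$ of \df{signed elements}. A list of signs \df{cancels} when it is all zero or contains both $+$ and $-$. For a tuple $y$, let $y[i\leftarrow x]$ be the result of replacing the $i$-th entry by $x$.

A rank $k$ \df{chirotope} is a nonzero map $\chi$ from $k$-tuples of signed elements to $\{0,+,-\}$ that is alternating, is odd in each entry, and for which the $k+1$ signs
\begin{equation}\label{eqGP}
-\chi(x_1,\dots,x_k)\,\chi(y),\qquad \chi(y_i,x_2,\dots,x_k)\,\chi(y[i\leftarrow x_1])\quad(1\le i\le k)
\end{equation}
always cancel. The \df{weak order} is given by $\chi\le\chi'$ when $\chi(T)\in\{0,\chi'(T)\}$ for all $T$. As a special case of \eqref{eqGP}, if $Z$ is a $(k-2)$-tuple and $[x,y]=\chi(Z,x,y)$, then the signs
\begin{equation}\label{eqThree}
[x_0,x_1][x_2,x_3],\qquad [x_0,x_2][x_3,x_1],\qquad [x_0,x_3][x_1,x_2]
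\end{equation}
cancel. Conversely, an alternating odd map is a chirotope if its support is the set of bases of a matroid and all lists \eqref{eqThree} cancel \cite[Theorem 3.6.2]{BLSWZ}.

\subsection{Lifts of graphs}

Graphs may have parallel edges but no loops. A \df{cycle} is a simple cycle with a direction, regarded as an integral 1-chain. Two parallel edges form a cycle. A \df{theta} is a union of three internally disjoint paths $p_1,p_2,p_3$, called its \df{branches}, between two \df{branch vertices}.

A \df{lift} of a graph $G$ is a map $\sigma$ from cycles to $\{0,+,-\}$ with $\sigma(-C)=-\sigma(C)$ such that the signs
\[
\sigma(p_1-p_2),\qquad\sigma(p_2-p_3),\qquad\sigma(p_3-p_1)
\]
cancel for every theta. A lift is \df{generic} when it never takes the value 0. We will often use the following restatement. Suppose $C_1$, $C_2$ and $C=C_1+C_2$ are the cycles of a theta. If $\sigma(C_1)=0$, then $\sigma(C)=\sigma(C_2)$. If $\sigma(C_1)=\sigma(C_2)$, then $\sigma(C)$ has the same value.

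Let $\Lambda(G)$ be the set of \emph{nonzero} lifts, with $\sigma\le\sigma'$ when $\sigma(C)\in\{0,\sigma'(C)\}$ for all $C$. Let $c(G)$ be the number of connected components of the poset $\Lambda(G)$ that contain a generic lift.

\section{Tools}\label{secTools}

All chains and homology groups have coefficients in $\mb F_2$ from now on, except for paths and cycles in graphs.

\subsection{Fixed points}

We use the Smith--Floyd inequality \cite[Chapter III, Theorem 4.1]{Bredon}, applied to one generator at a time.

\begin{theorem}\label{thmSmith}
If a group $(\mb Z/2)^r$ acts on a finite poset $Q$ by automorphisms, and $Q'$ is the poset of fixed elements, then $\beta(Q')\le\beta(Q)$.
\end{theorem}

\begin{lemma}\label{lemPascal}
For $0<k<n$,
\begin{align*}
\beta(\mcp_{k,n})&\ge\beta(\mcp_{k,n-1})+\beta(\mcp_{k-1,n-1}),\\
\beta(\omcp_{k,n})&\ge\max\big(\beta(\omcp_{k,n-1}),\,\beta(\omcp_{k-1,n-1})\big).
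\end{align*}
\end{lemma}

\begin{proof}
Let $s$ reorient the last element. Then $s\chi=\chi$ exactly when this element is a loop, and $s\chi=-\chi$ exactly when it is a coloop. So the fixed posets of $s$ and $-s$ in $\omcp_{k,n}$ are $\omcp_{k,n-1}$ and $\omcp_{k-1,n-1}$. The fixed poset of $s$ in $\mcp_{k,n}$ is the disjoint union of $\mcp_{k,n-1}$ and $\mcp_{k-1,n-1}$, with no relations between the two parts. Apply Theorem \ref{thmSmith}.
\end{proof}

\subsection{Forced signs}

By the \df{terms} of a determinant we mean the nonzero terms of its Leibniz expansion.

\begin{lemma}\label{lemLaplace}
Let $\chi$ be a chirotope with $\chi(b)=+$. For each signed element $x$, let $v_x\in\mb R^k$ be a vector whose $i$-th coordinate has sign $\chi(b[i\leftarrow x])$ for every $i$. If $\det(v_{x_1},\dots,v_{x_k})$ has no terms, then $\chi(x_1,\dots,x_k)=0$. If it has terms, all of sign $\eps$, then $\chi(x_1,\dots,x_k)=\eps$.
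\end{lemma}

\begin{proof}
We induct on the number of $x_j$ that are not of the form $\pm b_i$. If there are none, the statement holds because $\chi$ is alternating and odd. Otherwise we may assume that $x_1$ is one of them. The terms that use the $i$-th coordinate of $v_{x_1}$ are, up to positive factors, that coordinate times the terms for $(b_i,x_2,\dots,x_k)$. By induction, $\chi(b_i,x_2,\dots,x_k)\chi(b[i\leftarrow x_1])$ is $\eps$ if there is such a term, and is 0 if not. Now apply \eqref{eqGP} with $y=b$.
\end{proof}

\begin{lemma}\label{lemFlat}
Let $I,J$ be $r$-tuples in a rank $r$ flat of a chirotope $\chi$. Then
$\chi(I,K)\chi(J,K')=\chi(I,K')\chi(J,K)$ for all $(k-r)$-tuples $K,K'$.
\end{lemma}

\begin{proof}
Both sides vanish unless $I,J$ are bases of the flat and $K,K'$ are bases of the contraction by the flat. In that case $\chi(I,\cdot)$ and $\chi(J,\cdot)$ are both chirotopes of this contraction, so they agree up to a global sign.
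\end{proof}

\begin{lemma}\label{lemCut}
Let $\sigma$ be a generic lift of $G$, and let $F_1,F_2$ be vertex disjoint trees in $G$. Direct the edges between them from $F_1$ to $F_2$. For two such edges, write $f\succ f'$ when $\sigma$ is positive on the cycle in $F_1\cup F_2\cup\{f,f'\}$ that follows the direction of $f$. Then $\succ$ is a strict total order.
\end{lemma}

\begin{proof}
Three such edges form a theta together with the smallest subtrees of $F_1$ and $F_2$ that contain their ends. So $f\succ f'\succ f''\succ f$ is impossible.
\end{proof}

\subsection{Prisms}

We use simplicial chains on order complexes, where a sequence with a repeated element counts as 0. For order preserving maps $f\le g$ between posets, let
\[
\prism_{f,g}(q_0,\dots,q_d)=\sum_{i=0}^d\big(f(q_0),\dots,f(q_i),g(q_i),\dots,g(q_d)\big).
\]
Then $\partial\prism_{f,g}+\prism_{f,g}\partial=f_\#+g_\#$.

If $Q$ is the poset of nonempty cells of a polyhedral subdivision of a polytope, let $[Q]$ be the sum of its maximal chains. Then $\partial[Q]$ involves only cells in the boundary of the polytope.

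\section{The count}\label{secCount}

The theorems follow from two lemmas.

\begin{lemma}[Mirrors]\label{lemMirrors}
Let $G$ be a connected graph with $k\ge2$ vertices and edge set $E$, and let $n=2|E|+k$. Then $\beta(\mcp_{k,n})\ge c(G)$ and $\beta(\omcp_{k,n})\ge c(G)$.
\end{lemma}

\begin{lemma}[Locking]\label{lemLocking}
For all $m\ge2$ and $t\ge1$ there is a connected graph $G$ with 4 vertices and $58m+4t-34$ edges such that
\[
c(G)\ge(11m+t-10)!\cdot2^{mt-1}.
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thmMain}]
With $m=2$ and $t=1$ the graph has 86 edges, so
\[
\beta(\mcp_{4,176})\ge2\cdot13!=12\,454\,041\,600>38\,630\,900=\binom{176}4 .
\]
Let $e(k,n)=\beta(\mcp_{k,n})-\binom nk$. We have $e(0,n)=e(n,n)=0$, and Lemma \ref{lemPascal} gives $e(k,n)\ge e(k,n-1)+e(k-1,n-1)$. So $e$ is nonnegative, and it does not decrease when the rank or the corank is raised with the other held fixed. Hence $e(k,n)>0$ for $k\ge4$ and $n-k\ge172$. The remaining cases follow by duality.

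Now suppose that $\|\omcp_{k,n}\|\simeq\ogr_{k,n}$ for such a pair $(k,n)$. These spaces are then simply connected, and they are double covers of $\|\mcp_{k,n}\|$ and $\gr_{k,n}$. Let $R$ and $R'$ be the mod 2 cohomology rings of the two base spaces. In degree 1 they are spanned by the nonzero classes $\omega$ and $\omega'$ of the covers. By the theorem of Anderson and Davis \cite{AD1,AD2}, there is a surjective homomorphism of graded rings $R\to R'$. It must send $\omega$ to $\omega'$.

Let $a_j$ be the dimension of the cokernel of $\omega:R^{j-1}\to R^j$, let $z_j$ be the dimension of the kernel of $\omega:R^j\to R^{j+1}$, and define $a_j',z_j'$ from $R'$ in the same way. The Gysin sequences of the covers give $a_j+z_j=a_j'+z_j'$. Also $\sum a_j=\sum z_j$ and $\sum a'_j=\sum z'_j$, so $\sum a_j=\sum a_j'$. Surjectivity gives $a_j\ge a_j'$. Hence $a_j=a_j'$ and $z_j=z_j'$ for all $j$. Since $\dim R^j=\dim R^{j-1}-z_{j-1}+a_j$, and likewise for $R'$, we get $\dim R=\dim R'$. This contradicts $e(k,n)>0$.
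\end{proof}

\begin{proof}[Proof of Theorem \ref{thmGrowth}]
By duality we may assume $k\le n/2$. Let $q=n-k+4>n/2$, and take $m=\lfloor q/232\rfloor$ and $t=\lfloor q/16\rfloor$. The graph of Lemma \ref{lemLocking} has $2|E|+4=116m+8t-64\le q$. By Lemmas \ref{lemPascal} and \ref{lemMirrors}, both total Betti numbers are at least $2^{mt-1}$. Since $4\cdot232\cdot16<16000$, we have $mt-1\ge n^2/16000$ for large $n$.
\end{proof}

\begin{remark}
By Las Vergnas's description of single element extensions \cite[Section 7.1]{BLSWZ}, $\|\Lambda(G)\|$ is the extension space of the cographic oriented matroid of $G$. So Lemma \ref{lemLocking} also gives an explicit regular oriented matroid, of corank 3 on 86 elements, with disconnected extension space. We do not use this interpretation.
\end{remark}

\section{Mirrors}\label{secMirrors}

Here we prove Lemma \ref{lemMirrors}. Let $G$ have vertex set $\{1,\dots,k\}$. We may assume that $G$ has a cycle, since otherwise $c(G)=0$.

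\subsection{The fixed poset}

Attach to each vertex $i$ a \df{stub} $b_i$, which is an edge whose only end is $i$. Let $\bar E$ consist of $E$ and the stubs. A \df{half-edge} is a pair $(e,i)$ where $i$ is an end of $e\in\bar E$. Let $W$ be the set of half-edges and $W_i$ the set of those at $i$. Then $|W|=n$ and $|W_i|\ge2$. A set $A\subseteq W$ is \df{covering} when it meets every $W_i$. For a cycle $C$, let $C^+\subset W$ be the set of heads of its edges and $C^-\subset W$ the set of tails.

Our signed elements are the pairs $(e,\eta)$, where $e\in\bar E$ and $\eta$ assigns $\pm1$ to each end of $e$. We set $-(e,\eta)=(e,-\eta)$. So there are two elements on each edge of $G$ and one on each stub, $n$ in all. We write $b_i$ also for $(b_i,+1)$, and we let $b=(b_1,\dots,b_k)$. For $w\in\mb R^W$, let
\[
v_{(e,\eta)}(w)=\sum_{i\text{ an end of }e}\eta(i)\,w_{(e,i)}\,\mathbf e_i\in\mb R^k ,
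\]
where $\mathbf e_i$ is the $i$-th unit vector. For a $k$-tuple $T$ of signed elements, let $D_T(w)$ be the determinant of the corresponding vectors.

The group $\Gamma=\{\pm1\}^W$ acts on $\mb R^W$ coordinatewise, and on signed elements by multiplying $\eta$, so that $v_{\gamma x}(w)=v_x(\gamma w)$. It acts on $\omcp_{k,n}$ by $(\gamma\chi)(T)=\chi(\gamma T)$. Let $\gamma_a\in\Gamma$ be $-1$ exactly at the half-edge $a$, and let $s_i\in\Gamma$ be $-1$ exactly on $W_i$. Then $s_i$ reflects the $i$-th coordinate of $\mb R^k$, so $D_{s_iT}=-D_T$. Let
\[
\widetilde X=\{\chi\in\omcp_{k,n}: s_i\chi=-\chi\text{ for all }i\},\qquad X=\widetilde X/\pm .
\]
Both posets are $\Gamma$-invariant. The poset $\widetilde X$ is the fixed poset of the commuting involutions $-s_i$. The poset $X$ is a union of components of the fixed poset of the $s_i$ in $\mcp_{k,n}$, because the sign in $s_i\chi=\pm\chi$ is the same for comparable chirotopes. By Theorem \ref{thmSmith},
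\begin{equation}\label{eqSmith}
\beta(\widetilde X)\le\beta(\omcp_{k,n}),\qquad\beta(X)\le\beta(\mcp_{k,n}).
\end{equation}

\subsection{Frame chirotopes}

Let $T$ be a $k$-tuple of distinct elements. Let $G_T$ be the graph on all $k$ vertices with one edge or stub for each entry of $T$. A term of $D_T$ matches the vertices with incident entries. So $D_T$ has a term only if each component of $G_T$ has as many entries as vertices. In that case each component contains exactly one stub, doubled edge, or cycle of $G$. Expanding along leaves gives
\begin{equation}\label{eqFactor}
D_T(w)=\pm2^r\cdot(\text{a monomial})\cdot\prod_C\big(w^{C^+}\pm w^{C^-}\big).
\end{equation}
Here $r$ is the number of doubled edges, $w^A=\prod_{a\in A}w_a$, and the product is over the cycles of $G$ in $G_T$, which are vertex disjoint, with one direction chosen for each.

We call $C$ \df{balanced} in $T$ when its factor is $w^{C^+}-w^{C^-}$. This happens exactly when the product of $-\eta(\text{head})\eta(\text{tail})$ over the entries on $C$ is $+1$. If no cycle is balanced, then all terms of $D_T$ have the same sign for $w\ge0$.

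For a cycle $C$, let $T_C$ be the following tuple. If $i$ is a vertex of $C$, the $i$-th entry lies on the edge of $C$ entering $i$, with $\eta=+1$ at the head and $\eta=-1$ at the tail. Otherwise the $i$-th entry is $b_i$. Then $D_{T_C}$ is $w^{C^+}-w^{C^-}$ times a monomial.

\begin{definition}[Frame chirotope]
Let $\sigma$ be a sign function on cycles with $\sigma(-C)=-\sigma(C)$, and let $A$ be covering. Let $\chi_{\sigma,A}(T)=0$ if $D_T$ is the zero polynomial. Otherwise let
\[
\chi_{\sigma,A}(T)=\sign D_T(w),
\]
where $w\ge0$ has support $A$ and satisfies $\sign(w^{C^+}-w^{C^-})=\sigma(C)$ for each cycle $C$ in $G_T$ with $C^+\cup C^-\subseteq A$. Let $M=\chi_{0,W}$.
\end{definition}

Such a $w$ exists because the cycles are disjoint, and by \eqref{eqFactor} the choice does not matter. The map $\chi_{\sigma,A}$ is alternating and odd. Since $G_{\gamma T}=G_T$ and $D_{\gamma T}(w)=D_T(\gamma w)$, we have
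\begin{equation}\label{eqSym}
s_i\chi_{\sigma,A}=-\chi_{\sigma,A},\qquad \gamma_a\chi_{\sigma,A}=\chi_{\sigma,A}\ \text{ for }a\notin A .
\end{equation}

Let $Y=\{w\ge0:\sum_{a\in W_i}w_a=1\text{ for all }i\}$. This is a product of simplices, and its nonempty faces are the sets $Y_A$ of points supported in a covering set $A$. Define
\[
\mu:\mb R^W\to\mb R^{\bar E},\quad\mu(w)_e=\sum_{i\text{ an end of }e}w_{(e,i)},\qquad\Pi=\mu(Y),\qquad d=\dim\Pi .
\]
Let $\mc F$ be the poset of covering sets $A$ for which $Y_A$ is the preimage in $Y$ of a face of $\Pi$. We identify $\mc F$ with the poset of nonempty faces of $\Pi$. Its top element is $W$. For $A\in\mc F$ and any cycle $C$,
\begin{equation}\label{eqFace}
C^+\subseteq A\quad\Longrightarrow\quad C^-\subseteq A .
\end{equation}
Indeed, starting at a relative interior point of $Y_A$, we can shift a little weight from $C^+$ to $C^-$ without leaving $Y$ and without changing $\mu$. For a generic lift $\sigma$, let
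\[
\mc T_\sigma=\{A\text{ covering}:\sigma(C)=+\text{ for every cycle $C$ with }C^+\subseteq A\}.
\]
Note that $W\notin\mc T_\sigma$. We prove the next four lemmas in Section \ref{secFrames}.

\begin{lemma}[Chirotopes]\label{lemChirotope}
Let $\sigma$ be 0 or a generic lift, and let $A$ be covering. Then $\chi_{\sigma,A}\in\widetilde X$ and $\chi_{0,A}\le\chi_{\sigma,A}$. If $A\in\mc F$, or if $\sigma$ is generic and $A\in\mc T_\sigma$, then $\chi_{\sigma,A}\le\chi_{\sigma,A'}$ for all $A'\supseteq A$.
\end{lemma}

\begin{lemma}[Subdivision]\label{lemSubdivision}
If $\sigma$ is a generic lift, then $\mu$ maps $\bigcup_{A\in\mc T_\sigma}Y_A$ bijectively onto $\Pi$. Hence $\mc T_\sigma$ is the poset of cells of a polyhedral subdivision of $\Pi$.
\end{lemma}

\begin{lemma}[Below]\label{lemBelow}
There is an order preserving map $\rho:\widetilde X_{<M}\to\mc F\setminus\{W\}$ such that $\chi_{0,A}<M$ and $\rho(\chi_{0,A})=A$ for all $A\in\mc F\setminus\{W\}$.
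\end{lemma}

\begin{lemma}[Above]\label{lemAbove}
There is an order preserving map $\pi:\widetilde X_{>M}\to\Lambda(G)$ such that $\chi_{\sigma,W}>M$ and $\pi(\chi_{\sigma,W})=\sigma$ for every generic lift $\sigma$.
\end{lemma}

\subsection{Cycles and cocycles}

\begin{proof}[Proof of Lemma \ref{lemMirrors}]
We treat $\widetilde X$ and $X$ together. The posets below and above $\pm M$ in $X$ are the same as those below and above $M$ in $\widetilde X$, so $\rho$ and $\pi$ are available in both cases. In the case of $X$, let $\Gamma_0$ be the group generated by the $s_i$. In the case of $\widetilde X$, let $\Gamma_0$ consist of the products of an even number of the $s_i$. Then $\Gamma_0$ acts trivially on the poset in question, and it contains no $\gamma_a$ since $|W_i|\ge2$.

\emph{Cocycles.} Fix a maximal chain $B_0<\dots<B_{d-1}$ of $\mc F\setminus\{W\}$. For a component $U$ of $\Lambda(G)$, let $\xi_U$ be the $(d+1)$-cochain that is 1 exactly on the simplices
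\[
N_0<\dots<N_{d-1}<M<N\qquad\text{with $\rho(N_i)=B_i$ for all $i$ and $\pi(N)\in U$.}
\]
A $(d+2)$-simplex with such a facet contains $M$, and has either $d$ elements below $M$ and two above, or $d+1$ below and one above. In the first case, the two upper elements are sent by $\pi$ to the same component, so deleting either gives such a facet. In the second case, $\rho$ sends the lower elements to $B_0,\dots,B_{d-1}$ with one repetition, since this chain is maximal. In both cases there are exactly two such facets. So $\xi_U$ is a cocycle.

\emph{Cycles.} Let $\sigma$ be a generic lift. For $A\in\mc T_\sigma$, let $\bar A$ be the smallest member of $\mc F$ containing $A$. By Lemma \ref{lemChirotope} we have order preserving maps $f_0\le f$ on $\mc F$ and $g\le\bar g$ on $\mc T_\sigma$, given by
\[
f_0(A)=\chi_{0,A},\qquad f(A)=\chi_{\sigma,A},\qquad g(A)=\chi_{\sigma,A},\qquad\bar g(A)=\chi_{\sigma,\bar A}.
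\]
Let
\[
z_\sigma=\prism_{f_0,f}[\mc F]+\prism_{g,\bar g}[\mc T_\sigma].
\]
The map $A\mapsto\bar A$ sends each cell of the subdivision to the smallest face of $\Pi$ containing it. Each complete flag of faces of $\Pi$ is the image of exactly one complete flag of cells: an $(i-1)$-cell in the boundary of an $i$-dimensional face lies in exactly one $i$-cell of that face. So $\bar g_\#[\mc T_\sigma]=f_\#[\mc F]$, and
\[
\partial z_\sigma=(f_0)_\#[\mc F]+g_\#[\mc T_\sigma]+\prism_{f_0,f}\partial[\mc F]+\prism_{g,\bar g}\partial[\mc T_\sigma].
\]
The first summand does not depend on $\sigma$. In each simplex of the other three, all vertices have the form $\chi_{0,A}$ or $\chi_{\sigma,A}$ with $A$ inside a common proper subset of $W$. By \eqref{eqSym}, such a simplex is fixed by some $\gamma_a$. Since $\gamma_a\notin\Gamma_0$, the sum of its translates over $\Gamma/\Gamma_0$ is zero. Hence, for any two generic lifts $\sigma,\sigma'$, the chain
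\[
Z_{\sigma,\sigma'}=\sum_{\gamma\in\Gamma/\Gamma_0}\gamma(z_\sigma+z_{\sigma'})
\]
is a $(d+1)$-cycle.

\emph{Pairing.} We first find the simplices of $\gamma z_\sigma$ that contain $M$. Suppose $\gamma M$ is one of the vertices $\chi_{0,A}$ or $\chi_{\sigma,A}$, up to sign in the case of $X$. Compare the values on $b$ and on the tuples $b[i\leftarrow(e,\eta)]$ with $i$ an end of $e$. This shows that $A=W$ and that $\gamma$ is constant on each $W_i$. In the case of $\widetilde X$ it also shows that $\gamma$ is $-1$ on an even number of the $W_i$. So $\gamma\in\Gamma_0$, and the vertex is $\chi_{0,W}$ because $\chi_{\sigma,W}>M$.

Thus only $z_\sigma$ itself has simplices containing $M$. They are
\[
\chi_{0,A_0}<\dots<\chi_{0,A_{d-1}}<M<\chi_{\sigma,W},
\]
one for each maximal chain $A_0<\dots<A_{d-1}$ of $\mc F\setminus\{W\}$. By Lemmas \ref{lemBelow} and \ref{lemAbove}, $\xi_U(z_\sigma)$ is 1 if $\sigma\in U$ and 0 otherwise.

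Choose generic lifts $\sigma_1,\dots,\sigma_c$ in distinct components $U_1,\dots,U_c$, where $c=c(G)$. For $i,j<c$, we have $\xi_{U_i}(Z_{\sigma_j,\sigma_c})=1$ exactly when $i=j$. So $\dim H_{d+1}\ge c-1$. Adding $H_0$ and using \eqref{eqSmith} completes the proof.
\end{proof}

\section{Frames}\label{secFrames}

We keep the notation of Section \ref{secMirrors}. The following construction is used twice.

\begin{claim}\label{claimBasis}
Let $A$ be covering and let $y$ be a vertex of $Y_A$. There is a tuple $T$, with $\mu(y)_e$ entries on each $e\in\bar E$, such that $D_T(w)\neq0$ for all $w\ge0$ with support $A$.
\end{claim}

\begin{proof}
The vertex $y$ chooses a half-edge in $A\cap W_i$ for each $i$. Take an element on each chosen edge or stub, and take both elements on an edge that is chosen twice. If a cycle is balanced, exchange one of its entries for the other element on the same edge. Then all terms of $D_T(w)$ have the same sign, and $y$ provides a term.
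\end{proof}

\subsection{The chirotope axioms}

\begin{proof}[Proof of Lemma \ref{lemChirotope}]
The map $\chi_{0,A}$ is realized by the vectors $v_x(1_A)$, where $1_A$ is the indicator vector of $A$. These span $\mb R^k$ by Claim \ref{claimBasis}.

Let $\sigma$ be generic. By \eqref{eqFactor}, $\chi_{\sigma,A}(T)\ne0$ exactly when $D_T$ remains a nonzero polynomial after the variables outside $A$ are set to 0. So the support of $\chi_{\sigma,A}$ is the set of bases of the matroid realized by algebraically independent weights on $A$.

It remains to check \eqref{eqThree}. Fix $Z$ and $x_0,\dots,x_3$. It suffices to find one $w$ that computes $\chi_{\sigma,A}$ on all six tuples $T=(Z,x_i,x_j)$. We may assume $D_T\ne0$ for one of them. Then the graph of $Z$ has exactly two components $F_1,F_2$ that are trees without a stub. Each other component already contains a stub, a doubled edge, or a cycle. So if $D_T\neq0$, every cycle in $G_T$ is of one of three kinds:
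\begin{enumerate}
\item a cycle in the graph of $Z$;
\item the cycle closed by one edge with both ends in $F_1$ or both ends in $F_2$;
\item the cycle closed by two edges joining $F_1$ to $F_2$.
\end{enumerate}
We assign a real number $y_e$ to each directed edge, with the opposite number for the reverse direction, so that the sum along each such cycle $C$ has sign $\sigma(C)$. Put $y=0$ on $F_1$ and $F_2$. The cycles of the first two kinds can then be handled one at a time, since each has an edge that lies in no other listed cycle. For the third kind, let $y$ increase along the order of Lemma \ref{lemCut}.

Take positive weights whose ratio at the head and tail of $e$ is $\exp(y_e)$, and then set the weights outside $A$ to 0. This is the required $w$. So $\chi_{\sigma,A}$ is a chirotope, and it lies in $\widetilde X$ by \eqref{eqSym}.

We check the inequalities on each factor of \eqref{eqFactor}. Replacing $\sigma$ by 0 changes only the signs of factors $w^{C^+}-w^{C^-}$, and changes them to 0. Enlarging $A$ keeps a positive variable or a positive sum positive. It keeps the sign of $w^{C^+}-w^{C^-}$ if $C^+\cup C^-\subseteq A$, and this sign is 0 on $A$ if neither half lies in $A$. After reversing $C$ if necessary, the remaining case is $C^+\subseteq A$ and $C^-\not\subseteq A$. For $A\in\mc F$ this is excluded by \eqref{eqFace}. For $A\in\mc T_\sigma$ we have $\sigma(C)=+$, so the factor is positive for both $A$ and $A'$.
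\end{proof}

\subsection{The subdivision}

\begin{proof}[Proof of Lemma \ref{lemSubdivision}]
Let $\nu(w)$ consist of $\mu(w)$ together with the sums of $w$ over the sets $W_i$. Let $\mc C=\nu(\mb R_{\ge0}^W)$. Call $A\subseteq W$ \df{allowed} when $C^+\subseteq A$ implies $\sigma(C)=+$. It suffices to show that $\nu$ is a bijection from the nonnegative vectors with allowed support onto $\mc C$. The lemma follows by setting the sums over the $W_i$ equal to 1.

A vector in $\ker\nu$ vanishes on the stubs and takes opposite values at the two ends of each edge. It is thus a circulation in $G$. So $\dim\ker\nu=|E|-k+1$ and $\dim\mc C=|E|+2k-1$. If $w\ne w'$ are nonnegative and $\nu(w)=\nu(w')$, then the circulation $w-w'$ contains a directed cycle $C$, so $w-w'$ is positive on $C^+$ and negative on $C^-$. If both supports were allowed, we would get $\sigma(C)=\sigma(-C)=+$. This proves injectivity.

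Let $F$ be a spanning tree of $G$. Direct each edge $e\notin F$ so that $\sigma$ is positive on its fundamental cycle. Let $A_F$ consist of the half-edges of the stubs, both half-edges of each edge of $F$, and the head of each other edge. Then $|A_F|=\dim\mc C$.

We claim that $A_F$ is allowed. Let $C^+\subseteq A_F$, and induct on the number of edges of $C$ outside $F$. If there is one, then $C$ is a positive fundamental cycle. Otherwise, deleting these edges from $C$ leaves at least two components. A shortest path in $F$ between two of these components forms a theta with $C$, and splits it as $C=C_1+C_2$. Each $C_i$ has fewer edges outside $F$ and has $C_i^+\subseteq A_F$. So $\sigma(C_1)=\sigma(C_2)=+$, and hence $\sigma(C)=+$.

By injectivity, the cones $\mc C_F=\nu(\mb R_{\ge0}^{A_F})$ are simplicial and full dimensional in $\mc C$, and distinct cones have disjoint interiors. Consider the facet of $\mc C_F$ obtained by removing $a=(e,i)$ from $A_F$. We show that it lies in the boundary of $\mc C$ or is a facet of a second such cone. If $e\notin F$, the coordinate $\mu(w)_e$ vanishes on the facet, so the facet lies in the boundary.

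Suppose $e\in F$. Let $F_1\ni i$ and $F_2$ be the components of $F-e$, and order the edges between them by Lemma \ref{lemCut}. The set $A_F-a$ contains only the $F_2$-end of each edge $f\succeq e$, and only the $F_1$-end of each edge $f\prec e$. The total weight of $w$ on the $F_1$-ends of the edges between $F_1$ and $F_2$ is a linear function of $\nu(w)$. It is nonnegative and not identically zero on $\mc C$. If $e$ is the least edge, this function vanishes on the facet, so the facet lies in the boundary. Otherwise let $f$ be the greatest edge below $e$. Then $A_{F-e+f}$ is $A_F-a$ together with the $F_2$-end of $f$, which gives the second cone.

Let $\Omega$ be the relative interior of $\mc C$ with all faces of codimension at least 2 of the cones $\mc C_F$ removed. It is connected and dense in $\mc C$. The union of the cones meets $\Omega$ in a nonempty set that is closed and, by the previous two paragraphs, open in $\Omega$. So the union contains $\Omega$, and being closed it equals $\mc C$.
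\end{proof}

\subsection{Below $M$}

\begin{proof}[Proof of Lemma \ref{lemBelow}]
For a tuple $T$, let $\deg T\in\mb R^{\bar E}$ count the entries on each edge and stub. If $D_T(1_A)$ has a term, then $\deg T\in\mu(Y_A)$. For $N\le M$, let $\rho(N)$ be the smallest face of $\Pi$ that contains $\deg T$ for all bases $T$ of $N$. This is order preserving. By Claim \ref{claimBasis}, $\rho(\chi_{0,A})=A$ for $A\in\mc F$. Together with Lemma \ref{lemChirotope}, this gives $\chi_{0,A}<M$ for $A\neq W$. We must show that $\rho(N)$ is a proper face for every $N\in\widetilde X_{<M}$.

The $s_i$ permute the elements on a given edge transitively. So if $N$ has a loop on $e\in\bar E$, then all elements on $e$ are loops, and $\rho(N)$ lies in the proper face where the $e$-th coordinate is 0. Assume from now on that $N$ has no loops.

Then $b$ is a basis of $N$. Otherwise there would be a signed circuit among the $b_i$ with at least two elements. If $b_i$ is one of them, applying $s_i$ would change one sign of this circuit and produce another signed circuit, which is impossible. So $N(b)=+$.

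Since $N\le M$, the value $N(b[i\leftarrow(e,\eta)])$ is 0 if $i$ is not an end of $e$, and is 0 or $\eta(i)$ if it is. Whether it is 0 does not depend on $\eta$, by the symmetry under $s_j$ for the other end $j$ of $e$. Let $A$ be the set of half-edges $(e,i)$ for which it is nonzero. Then Lemma \ref{lemLaplace} applies to $N$ and the vectors $v_x(1_A)$. In particular $\deg T\in\mu(Y_A)$ for every basis $T$ of $N$.

A basis of $M$ has no balanced cycle. So if $A=W$, Lemma \ref{lemLaplace} would give $N=M$. Hence $A\ne W$. Since there are no loops, some edge $e$ with ends $i,j$ has $(e,i)\notin A$ and $(e,j)\in A$.

Let $S$ be the set of vertices that can be reached from $j$ along directed paths whose heads all lie in $A$. Suppose $i\in S$. Closing such a path with $e$ gives a cycle $C$ with $C^+\subseteq A$ and $C^-\not\subseteq A$. Then $D_{T_C}(1_A)$ has exactly one term, so $N(T_C)\ne0=M(T_C)$, which is a contradiction. So $i\notin S$.

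For $w\in Y$, the sum of $\mu(w)_f$ over the $f\in\bar E$ with an end in $S$ equals $|S|$ plus the weight of $w$ on the outer ends of the edges leaving $S$. None of these outer ends is in $A$, and $(e,i)$ is one of them. So this linear function attains its minimum over $\Pi$ everywhere on $\mu(Y_A)$, and is not constant on $\Pi$. Thus $\rho(N)$ is a proper face.
\end{proof}

\subsection{Above $M$}

\begin{proof}[Proof of Lemma \ref{lemAbove}]
For $N\in\widetilde X$ with $N\ge M$, define $\sigma=\pi(N)$ by $\sigma(C)=N(T_C)$. The tuple $T_{-C}$ is obtained from $T_C$ by negating the entries on $C$ and shifting them cyclically, so $\sigma(-C)=-\sigma(C)$. The map $\pi$ is order preserving, and $\pi(\chi_{\tau,W})=\tau$ for $\tau$ zero or generic. So $\chi_{\tau,W}>M$ for generic $\tau$, by Lemma \ref{lemChirotope}. It remains to show that $\sigma$ is a lift, and that it is nonzero when $N\ne M$. Both will follow from the identity
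\begin{equation}\label{eqAbove}
N=\chi_{\sigma,W}.
\end{equation}

If $i$ is not an end of $e$, then $s_i$ fixes every entry of $b[i\leftarrow(e,\eta)]$, so $N$ vanishes on this tuple. If $i$ is an end of $e$, the value is $\eta(i)$ since $N\geq M$. So Lemma \ref{lemLaplace} applies with the vectors $v_x(1_W)$. It proves \eqref{eqAbove} on tuples $T$ for which $D_T$ has no terms or no cycle is balanced.

For the other tuples we induct on the number of balanced cycles. Let $C$ be balanced in $T$. Both sides of \eqref{eqAbove} change in the same way when we apply an $s_i$, negate an entry, or permute the entries. Since $C$ is balanced, we can use these operations to make $T$ agree with $T_C$ in the positions indexed by the vertices of $C$. Let $T'$ be obtained from $T$ by putting $b_i$ in each such position $i$. The entries on $C$ lie in the flat of $N$ spanned by these $b_i$. So Lemma \ref{lemFlat} gives $N(T)=N(T_C)N(T')$. By block triangularity we also have $D_TD_b=D_{T_C}D_{T'}$. Since $T'$ has fewer balanced cycles,
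\[
N(T)=\sigma(C)\,\chi_{\sigma,W}(T')=\chi_{\sigma,W}(T).
\]
This proves \eqref{eqAbove}. In particular $\sigma=0$ only for $N=M$.

Now consider a theta with branches $p_1,p_2,p_3$ directed from $i$ to $j$. On each of its edges take the signed element that is $+1$ at the head and $-1$ at the tail. Let $x_r$ be the one on the last edge of $p_r$. Let $Z$ consist of the others, together with the stubs at the vertices outside the theta. Let $x_0=b_i$.

For $w>0$, the vector of $x_r$ is congruent modulo the vectors of $Z$ to a positive multiple of $w^{p_r^+}\mathbf e_j-w^{p_r^-}\mathbf e_i$. Here $p_r^+$ and $p_r^-$ are the sets of heads and tails of $p_r$. So by \eqref{eqAbove}, up to one common sign, $[x_0,x_r]=+$ and $[x_r,x_{r'}]=\sigma(p_r-p_{r'})$ for distinct $r,r'\in\{1,2,3\}$. Thus \eqref{eqThree} is exactly the condition on this theta in the definition of a lift.
\end{proof}

\section{Locking}\label{secLocking}

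Here we prove Lemma \ref{lemLocking}. We first give a family of triangles that can only vanish all at once. We then arrange that if they vanish, so does the entire lift.

\subsection{Boxes}\label{subBoxes}

Let $K$ be the infinite graph on the vertices $1,2,3,4$ that has, for each pair $i<j$ and each $r\in\mb Z$, one edge of \df{class} $ij$ and \df{height} $r$. Traversing this edge from $i$ to $j$ contributes $r$, and traversing it backward contributes $-r$. This defines the height $\hgt$ of a path or cycle.

For $x\in\mb Z^4$, let $K(x)$ be the copy of $K_4$ whose edge of class $ij$ has height $x_j-x_i$. A connected subgraph of $K$ whose cycles all have height 0 lies in some $K(x)$. Let $\tri_1(x),\dots,\tri_4(x)$ be the triangles of $K(x)$ with the cyclic vertex orders $234$, $143$, $124$, $132$. They sum to 0, and the 4-cycles of $K(x)$ are the sums of two of them. The triangle $\tri_l(x)$ does not depend on $x_l$.

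Give an edge $e$ of height $r$ the sign
\[
\eps(e)=\begin{cases}
+1&\text{in classes 12 and 34},\\
(-1)^r&\text{in classes 13 and 24},\\
(-1)^{\lfloor r/2\rfloor}&\text{in classes 14 and 23}.
\end{cases}
\]
The three edges of $K(x)$ at a vertex $l$ include one from each row. So we have the following property.
\begin{itemize}
\item[$(*)$] As $x_l$ runs through four consecutive integers, one edge at $l$ always has sign $+1$, and the other two take each of the four pairs of signs once.
\end{itemize}
Let $\theta_l(x)$ be the product of the signs of the edges of $\tri_l(x)$, multiplied by $-1$ if $l=1$. Each edge lies in two triangles, so $\theta_1\theta_2\theta_3\theta_4=-1$. Hence exactly one of the four signs $\theta_l(x)$ differs from the other three. We call this $l$ the \df{odd index} of $x$.

Let $g_x$ be the linear function on the cycle space of $K(x)$ with $g_x(\tri_l(x))=3\theta_l(x)$ for the odd index and $g_x(\tri_l(x))=\theta_l(x)$ for the others. It exists because these four values sum to 0. It is $\pm2$ on each 4-cycle. For a cycle $C$ of $K$, let
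\[
\sigma_0(C)=\begin{cases}\sign\hgt(C)&\text{if }\hgt(C)\ne0,\\ \sign g_x(C)&\text{if }C\subseteq K(x).\end{cases}
\]
This is well defined, because a 4-cycle determines $K(x)$, and $\theta_l(x)$ depends only on the triangle $\tri_l(x)$.

The map $\sigma_0$ is a generic lift of $K$. Indeed, the heights of the three cycles of a theta sum to 0. If they are not all 0, then both signs occur. If they are all 0, then the theta lies in some $K(x)$, and the same reasoning applies to $g_x$.

A \df{box} is a product of four sets of four consecutive integers.

\begin{claim}\label{claimBox}
Let $Q$ be a box, and let $\sigma$ be a lift of $\bigcup_{x\in Q}K(x)$ with $\sigma(\tri_l(x))\in\{0,\theta_l(x)\}$ for all $x\in Q$ and all $l$. Then these values are all zero or all nonzero.
\end{claim}

\begin{proof}
A \df{line} in direction $l$ consists of four points of $Q$ that differ only in $x_l$. Its points share the triangle $\tri_l$.

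First, each line in direction $l$ has exactly one point with odd index $l$. Let $\eps_i$ be the sign of the edge of $K(x)$ between $l$ and $i$, and let $P$ be the product of these three signs. Along the line, $P\theta_i$ is a constant multiple of $\eps_i$ for each $i\ne l$. So the three signs $\theta_i$ with $i\neq l$ agree exactly when the triple $(\eps_i)$ equals a fixed triple or its negative. By $(*)$ this happens once.

Second, if $l$ is the odd index of $x$ and $\sigma(\tri_l(x))=0$, then $\sigma$ vanishes on all four triangles of $K(x)$. Let $i,j,j'$ be the other indices. After replacing $\sigma$ by $-\sigma$ if necessary, $\sigma$ is nonnegative on $\tri_i,\tri_j,\tri_{j'}$. Then $\sigma(\tri_l+\tri_i)=\sigma(\tri_i)\ge0$. Also $\sigma(\tri_j+\tri_{j'})\ge0$, with equality only if $\sigma$ vanishes on both summands. These two 4-cycles are negatives of each other, so all the values are 0.

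Let $L$ be the set of lines on whose triangle $\sigma$ vanishes. Let $Z$ be the set of points at which $\sigma$ vanishes on all four triangles. The two statements above give an injection from $L$ to $Z$, so $|L|\le|Z|$. Each point of $Z$ lies on four lines of $L$, and each line has four points. So the number of incidences between $Z$ and $L$ is $4|Z|$ and is at most $4|L|$. Hence equality holds, and every point on a line of $L$ belongs to $Z$. Thus $Z$ contains each line that it meets, and is empty or all of $Q$. If it is empty, so is $L$.
\end{proof}

\subsection{Tubes}\label{subTubes}

Fix $m\ge2$ and $t\ge1$. Let $I=\{0,1,2,3\}$ and $J=\{3-t,\dots,11(m-1)\}$. For $0\le j<m$, the $j$-th \df{tube} is
\[
Q_j=J\times(11j+I)\times I\times I,
\]
and $K_j$ is the union of the $K(x)$ with $x\in Q_j$. Let $u_r$ be the edge of $K$ of class 12 and height $r$. Every $K_j$ contains $u_0,\dots,u_t$. The classes 13, 14 and 34 are the same in all $K_j$. Each edge of class 23 or 24 belongs to at most one $K_j$.

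Let $G$ be the union of the $K_j$ together with $t$ \df{extra} edges $e_0,\dots,e_{t-1}$ of class 12. The numbers of edges of $G$ are as follows.
\[
\begin{array}{c|c|c|c}
\text{class 12}&\text{classes 13, 14}&\text{classes 23, 24}&\text{class 34}\\\hline
22m+2t-21&11m+t-10\text{ each}&7m\text{ each}&7
\end{array}
\]
The total is $58m+4t-34$.

Informally, the extra edge $e_s$ lies between $u_s$ and $u_{s+1}$, and each tube treats it as a copy of one of the two. If two tubes disagree, then collapsing the triangles will force $u_s$ and $u_{s+1}$ together.

\begin{definition}[Rounding]
A \df{rounding} is a matrix $\delta=(\delta_{s,j})$ of zeros and ones, indexed by $0\le s<t$ and $0\le j<m$, whose row $s=0$ is not constant. There are at least $2^{mt-1}$ roundings. The \df{level} in tube $j$ of an edge of class 12 is
\[
\ell_j(u_r)=r,\qquad\ell_j(e_s)=s+\delta_{s,j}.
\]
\end{definition}

We now define a lift $\tau=\tau_\delta$. A \df{route} is a path in $G$ from 1 to 2. It is \df{direct} when it is a single edge. An indirect route $p$ is a path in $K$, and we say that it is in tube $j$ when its last edge is in $K_j$. There is an integer $r(p)\in\{\hgt(p)-1,\hgt(p)\}$ such that $\sigma_0(p-u_r)=+$ exactly when $r\le r(p)$.

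\begin{definition}[The lift $\tau$]
Let $\kappa_j(r)=r+\frac34$ if $0\le r<t$ and $\delta_{r,j}=0$, and let $\kappa_j(r)=r+\frac14$ otherwise. Give each route a position
\[
\lambda(u_r)=r,\qquad\lambda(e_s)=s+\tfrac12,\qquad\lambda(p)=\kappa_j(r(p))\ \text{ for $p$ indirect in tube $j$}.
\]
A cycle through both 1 and 2 has the form $p-q$ for internally disjoint routes $p,q$. If $\lambda(p)\ne\lambda(q)$, let $\tau(p-q)=\sign(\lambda(p)-\lambda(q))$. On all other cycles, let $\tau=\sigma_0$.
\end{definition}

A direct route shares its position with no other route. So we only use $\sigma_0$ on cycles without an edge of class 12, where it is defined. For a direct route $u$, we have $\lambda(u)<\kappa_j(r)$ exactly when $\ell_j(u)\le r$. Hence
\begin{equation}\label{eqLevel}
\tau(p-u)=\sigma_0(p-u_{\ell_j(u)})\qquad\text{for $u$ direct and $p$ indirect in tube $j$.}
\end{equation}

Two indirect routes are \df{neighbors} when one is obtained from the other by replacing a proper subpath with a path that is otherwise disjoint from the route. Their difference is then a cycle that misses 1 or 2.

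\begin{claim}\label{claimMonotone}
If $p,p'$ are neighbors and $\sigma_0(p-p')=+$, then $\lambda(p)\ge\lambda(p')$.
\end{claim}

\begin{proof}
Suppose $p$ and $p'$ are in the same tube. Together with any $u_r$ they form a theta in $K$. So $\sigma_0(p'-u_r)=+$ implies $\sigma_0(p-u_r)=+$. Hence $r(p)\ge r(p')$, and $\kappa_j$ is increasing.

Suppose they are in different tubes. The cycle $p-p'$ contains both last edges, so it misses 1. It thus consists of these two edges and at most one edge of class 34. A last edge in tube $j$ contributes a height within 3 of $11j$, and an edge of class 34 contributes at most 3 in absolute value. So $|\hgt(p)-\hgt(p')|\ge11-9=2$. Since $\sigma_0(p-p')=+$, we get $\hgt(p)\ge\hgt(p')+2$. So $r(p)\ge r(p')+1$, and $\lambda(p)>r(p)\ge r(p')+1>\lambda(p')$.
\end{proof}

\begin{claim}\label{claimLift}
$\tau$ is a generic lift of $G$.
\end{claim}

\begin{proof}
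By construction, $\tau$ is never 0 and $\tau(-C)=-\tau(C)$. On a theta that misses 1 or 2, it agrees with $\sigma_0$. A theta that contains 1 and 2 has three routes $p_1,p_2,p_3$, any two of which are internally disjoint or neighbors, such that its cycles are $p_1-p_2$, $p_2-p_3$, $p_3-p_1$. There are three cases.
\begin{itemize}
\item If 1 and 2 are the branch vertices, take the branches.
\item If they are not, but lie on a common branch, take the part of that branch between them and the two other routes in the theta. Those two are neighbors.
\item If they are interior to different branches, the third branch is an edge of class 34. Take the routes with vertex orders $132$, $142$ and $1342$. The last is a neighbor of the other two.
\end{itemize}
Suppose $\tau$ had the same sign on all three cycles. After renumbering, this sign is $+$. The definition of $\tau$ and Claim \ref{claimMonotone} give $\lambda(p_1)\ge\lambda(p_2)\ge\lambda(p_3)\ge\lambda(p_1)$. So the positions are equal, the routes are indirect, and $\tau=\sigma_0$ on all three cycles. This is impossible because $\sigma_0$ is a lift.
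\end{proof}

\subsection{Collapse}

A \df{copy} of $K_j$ in $G$ is obtained by replacing each $u_r$ in $K_j$ by some edge of class 12 whose level in tube $j$ is $r$. In particular $K_j$ is a copy of itself. A \df{locked triangle} is the image of some $\tri_l(x)$, with $x\in Q_j$, in some copy of $K_j$. The value of $\tau$ on it is $\theta_l(x)$. For $l\in\{1,2\}$ this is the definition of $\tau$, and for $l\in\{3,4\}$ it is \eqref{eqLevel}. Let
\[
U_\delta=\{\sigma\in\Lambda(G):\sigma=\tau_\delta\text{ on all locked triangles}\}.
\]

\begin{claim}\label{claimCollapse}
A lift $\sigma$ of $G$ that vanishes on all locked triangles is 0.
\end{claim}

\begin{proof}
Call two parallel edges \df{tied} when they are equal or $\sigma$ vanishes on the cycle they form. By the condition on thetas, this is an equivalence relation, and replacing an edge of a cycle by a tied edge does not change $\sigma$. Also, if $\sigma$ vanishes on two triangles that differ in only one edge, then the two differing edges are tied.

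For each $s$ and $j$, there are two locked triangles that differ only in that one uses $e_s$ and the other uses $u_{\ell_j(e_s)}$. So these two edges are tied. Since row 0 of $\delta$ is not constant, $e_0$ is tied to both $u_0$ and $u_1$. Hence $u_0$ is tied to $u_1$.

Fix a tube $Q_j$. A \df{step} is a pair $(i,a)$ such that $a$ and $a+1$ lie in the $i$-th factor of $Q_j$. For $l\ne i$ and $c$ in the $l$-th factor, let $P(i,a;l,c)$ be the pair of edges between $i$ and $l$ in the graphs $K(x)$ with $x_l=c$ and $x_i\in\{a,a+1\}$.

Let $i,l,l'$ be distinct, and consider the two triangles on these vertices with $x_l=c$, $x_{l'}=c'$ and $x_i\in\{a,a+1\}$. They share their edge between $l$ and $l'$, and $\sigma$ vanishes on both. So $P(i,a;l,c)$ is tied if and only if $P(i,a;l',c')$ is tied. It follows that being tied depends only on the step $(i,a)$.

For steps $(i,a)$ and $(l,c)$ with $i\ne l$, we have $P(i,a;l,c+1)=P(l,c;i,a)$. So either all steps of $Q_j$ give tied pairs or none does. Every two parallel edges of $K_j$ with consecutive heights form one of these pairs, and $u_0,u_1$ are tied. Hence all parallel edges of $K_j$ are tied.

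All $K_j$ contain $u_0$ and have the same classes 13, 14 and 34. So within each of the classes 12, 13, 14 and 34, all edges of $G$ are tied. Take locked triangles on $1,2,3$ from two different tubes. Their edges of class 12 are tied, and so are their edges of class 13. So their edges of class 23 are tied. The same argument applies to class 24.

Thus all parallel edges of $G$ are tied, and $\sigma$ vanishes on all cycles of length 2. On any other cycle it equals its value on the corresponding cycle of a fixed $K(x)$ with $x\in Q_0$. There it vanishes on the triangles, and hence on the 4-cycles.
\end{proof}

\begin{claim}\label{claimClopen}
$U_\delta$ is a union of components of $\Lambda(G)$.
\end{claim}

\begin{proof}
An element above a member of $U_\delta$ lies in $U_\delta$. Let $\sigma\in\Lambda(G)$ be below a member of $U_\delta$. Claim \ref{claimBox} applies to every box in $Q_j$ in every copy of $K_j$, and each locked triangle belongs to such a box.

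The triangle $\tri_2(x)$ depends only on $x_1,x_3,x_4$ and has no edge of class 12. So any two of these boxes whose first factors intersect share a locked triangle, regardless of the tubes and copies. Since $J$ is an interval, $\sigma$ vanishes on all locked triangles or on none. The first option is excluded by Claim \ref{claimCollapse}. So $\sigma\in U_\delta$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemLocking}]
The permutations $\varphi$ of the $11m+t-10$ edges of class 13 are automorphisms of $G$, so they act on $\Lambda(G)$. We show that the generic lifts $\tau_\delta\circ\varphi$ lie in different components for different pairs $(\delta,\varphi)$. By Claim \ref{claimClopen}, it suffices to show that $\tau_{\delta'}\circ\varphi\in U_\delta$ implies $\varphi=\mathrm{id}$ and $\delta'=\delta$.

Suppose $\varphi$ moves an edge $e$. Choose $x\in Q_0$ with $e\in K(x)$, and let $x_4$ run through $I$. The four locked triangles $\tri_2(x)$ contain $e$, and $\tau_\delta$ takes both signs on them by $(*)$. Their images under $\varphi$ all have the same nonzero height and miss the vertex 2. So $\tau_{\delta'}\circ\varphi$ is constant on them, which is a contradiction. Hence $\varphi=\mathrm{id}$.

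Suppose $\delta'_{s,j}\ne\delta_{s,j}$. Let $r=s+\delta_{s,j}$ and $r'=s+\delta'_{s,j}$. Choose $x\in Q_j$ with $x_2-x_1=r$, and let $x_3$ run through $I$. Replacing $u_r$ by $e_s$ in $\tri_4(x)$ gives four triangles $p-e_s$ that are locked for $\delta$. Again $\tau_\delta$ takes both signs on them by $(*)$. But by \eqref{eqLevel}, $\tau_{\delta'}(p-e_s)=\sign(r-r')$ for all four, which is a contradiction. Hence $\delta'=\delta$.

There are at least $(11m+t-10)!\cdot2^{mt-1}$ pairs $(\delta,\varphi)$, and the lemma follows.
\end{proof}

\end{document}
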